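\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[left=3cm,right=3cm,top=3.5cm,bottom=3.5cm,a4paper]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{notation}[theorem]{Notation}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CQ}{\mathcal{Q}}
\newcommand{\CW}{\mathcal{W}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\eps}{\varepsilon}
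\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Nil}{Nil}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\REnd}{REnd}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[Traces as obstructions to smooth compactification]{Traces as obstructions to smooth categorical compactification \\ in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A dg category with a smooth categorical compactification is homotopically finitely presented, and To\"en asked about the converse. Efimov gave a counterexample in characteristic zero. His obstruction is Hodge-to-de Rham degeneration, which fails in positive characteristic. We construct a homotopically finitely presented dg category over $\Z$ that has no smooth categorical compactification over any field. Our obstruction is that, in a smooth and proper dg category, every endomorphism of negative degree has zero trace in Hochschild homology.
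\end{abstract}
\maketitle

\section{Introduction}

In noncommutative algebraic geometry a space is represented by a dg category, and geometric properties become finiteness conditions. Besides smoothness and properness there is the condition of being {\em homotopically finitely presented} (hfp for short), studied by To\"en and Vaqui\'e \cite{TV}. It says that the category is, up to homotopy, a retract of one given by finitely many generators and a differential. Smooth and proper dg categories are hfp, and hfp dg categories are smooth.

Open varieties provide the basic examples. Let $U$ be a smooth variety in characteristic zero and $\overline{U}$ a smooth compactification. Then $\Perf(U)$ is the quotient of the smooth and proper category $\Perf(\overline{U})$ by a subcategory with one generator. A presentation of this kind is called a {\em smooth categorical compactification}, and a dg category which has one is hfp. The following question asks for a noncommutative form of the theorems of Nagata and Hironaka. It is due to To\"en and is recorded, in characteristic zero, in \cite{Ef2}.

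\begin{question}\label{q:toen}
Does every hfp dg category over a field have a smooth categorical compactification?
\end{question}

There is a companion question of Orlov \cite{Or1}: does every proper dg algebra have a {\em categorical resolution}, that is, a fully faithful embedding into a smooth and proper dg category? The main results on the two questions are as follows.
\begin{itemize}
\item Kuznetsov--Lunts \cite{KL} constructed categorical resolutions of proper schemes in characteristic zero. Orlov \cite{Or2} and Raedschelders--Stevenson \cite{RS} treated finite dimensional and connective proper dg algebras under separability hypotheses.
\item Efimov \cite{Ef1} constructed smooth categorical compactifications of $D^b_{\rm coh}(X)$ for all separated schemes $X$ of finite type in characteristic zero.
\item Kaledin \cite{Ka} proved Hodge-to-de Rham degeneration for smooth and proper dg categories in characteristic zero. Mathew \cite{Ma} gave another proof.
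\item Efimov \cite{Ef2} derived obstructions from Kaledin's theorem and answered both questions negatively in characteristic zero.
\end{itemize}

Our concern is positive characteristic, where to our knowledge Question \ref{q:toen} has remained open. Degeneration then fails already for smooth projective surfaces \cite{Mu}. The degeneration theorems in characteristic $p$ assume a lift modulo $p^2$ and a bound on cohomological degrees in terms of $p$. Neither can be assumed of a compactification which is only supposed to exist. Thus the argument of \cite{Ef2} does not apply even when $p$ is large.

We answer Question \ref{q:toen} over all fields by a single example.

\begin{thmx}\label{thm:A}
There is an hfp dg category $\CB$ over $\Z$ such that $\CB\otimes k$ has no smooth categorical compactification for any field $k$. More strongly, there is no homological epimorphism from a smooth and proper dg category over $k$ to $\CB\otimes k$.
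\end{thmx}

The same example gives a proper algebra which embeds into an hfp category but has no categorical resolution.

\begin{thmx}\label{thm:B}
For every field $k$ there is an object of $\Perf(\CB\otimes k)$ whose endomorphism dg algebra is proper and has no categorical resolution.
\end{thmx}

In characteristic zero, examples with these properties are due to Efimov \cite{Ef2}. Ours resemble his, being glued from Koszul duals of truncated polynomial algebras. What changes is the obstruction.

\begin{thmx}\label{thm:C}
Let $A$ be a smooth and proper dg algebra over any field, $X$ a perfect $A$-module, and $f\in\Ext^{-d}_A(X,X)$ with $d\geq 1$. Then $\tr(f)=0$ in $HH_d(A)$.
\end{thmx}

On a smooth projective variety Theorem \ref{thm:C} is elementary, because $f$ respects the canonical truncations of $X$ and acts by zero on its cohomology sheaves. This is the filtration argument behind Lenzing's theorem on nilpotent elements \cite{Le}. For general $A$ we have no bounded $t$-structure on $\Perf(A)$ at our disposal. Smoothness does allow us to truncate with a bounded error, which suffices when $d$ is large compared with $A$. We then descend to all $d\geq 1$ by an induction through negative $K$-groups, using a construction of Land and Tamme \cite{LT}. The resulting $K$-theoretic statement is Theorem \ref{thm:comparison}. For $A=k$ it follows from the work of Antieau--Gepner--Heller \cite{AGH} and Burklund--Levy \cite{BL}; see also \cite{Ef3} for connectivity estimates of a similar nature.

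Section \ref{sec:prelim} collects what we need on traces, negative $K$-groups and coconnective dg algebras. Section \ref{sec:approx} constructs the approximate truncations. Section \ref{sec:comparison} carries out the induction and proves Theorem \ref{thm:C}. Section \ref{sec:application} constructs $\CB$ and proves Theorems \ref{thm:A} and \ref{thm:B}.

\subsection{Standing assumptions and notations}
\begin{enumerate}
\item $k$ is an arbitrary field. Complexes are $\Z$-graded cohomologically, and $HH_d$ is the cohomology of the Hochschild complex in degree $-d$.
\item Modules are right dg modules unless stated otherwise. We write $D(S)$ for the derived category of $S$, and $\Perf(S)$ for the category of perfect modules with its dg enhancement. Idempotents split in both. Tensor products are derived, and those without subscript are over the ground ring.
\item Functors between dg categories are dg quasi-functors.
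\item For classes of objects $\mathcal X$ and $\mathcal Y$, the class $\mathcal X*\mathcal Y$ consists of the objects $Z$ admitting an exact triangle $X\to Z\to Y$ with $X\in\mathcal X$ and $Y\in\mathcal Y$. This operation is associative.
\item A complex is {\em in degrees $\geq n$} if its cohomology vanishes in degrees $<n$.
\end{enumerate}

\section{Preliminaries}\label{sec:prelim}
The material of this section is standard. We include short proofs of the particular statements used later.

\subsection{Finiteness conditions}
A dg algebra $A$ over $k$ is {\em proper} if $H^*(A)$ is finite dimensional, and {\em smooth} if $A$ is a perfect bimodule. A module is {\em proper} if its total cohomology is finite dimensional.

\begin{definition}
A dg category is {\em finite cell} if it has finitely many objects and its underlying graded category is free on finitely many arrows $x_1,\dots,x_r$, with each $dx_i$ an expression in $x_1,\dots,x_{i-1}$. A dg category is {\em hfp} if, up to Morita equivalence, it is a homotopy retract of a finite cell one.
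\end{definition}

We use the following facts from \cite[Section 2]{TV}. An hfp dg category is smooth. A smooth and proper dg category is Morita equivalent to a dg algebra. A proper module over a smooth dg algebra is perfect.

\begin{definition}\label{def:compactification}
Let $\Phi:\Perf(A)\to\Perf(B)$ be a functor.
\begin{itemize}
\item $\Phi$ is a {\em homological epimorphism} if the right adjoint $\Phi_*:D(B)\to D(A)$ of its continuous extension is fully faithful.
\item $\Phi$ is a {\em smooth categorical compactification} of $B$ if $A$ is smooth and proper, $\Phi$ is a Verdier localization up to direct summands, and its kernel is generated by one object.
\end{itemize}
\end{definition}

A Verdier localization up to direct summands is a homological epimorphism \cite{Ne,Dr}.

\subsection{Traces}
Let $X$ be an object of a pretriangulated dg category $\CA$. A closed endomorphism $f$ of $X$ of degree $-d$ is a Hochschild cycle of length zero. Its class is the {\em trace} $\tr(f)\in HH_d(\CA)$. We identify $HH_*(\Perf(S))$ with $HH_*(S)$.

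\begin{lemma}\label{lem:trace}
\begin{enumerate}
\item The trace depends only on the isomorphism class of the pair $(X,f)$ in $H^*(\CA)$, and it is compatible with functors.
\item Let $u:X\to Y$ be closed of degree zero, and let $f$ and $g$ be closed endomorphisms of $X$ and $Y$ with $uf=gu$. Then the induced endomorphism of $\cone(u)$ has trace $\tr(g)-\tr(f)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Coboundaries and graded commutators of closed morphisms are Hochschild boundaries. This and the functoriality of the Hochschild complex give (1). For (2), consider the source, target and cone functors on the dg category of morphisms in $\CA$. By additivity of Hochschild homology \cite{Ke}, the map induced by the cone is the map induced by the target minus that induced by the source. Evaluate this identity on the trace of the endomorphism $(f,g)$ of $u$.
\end{proof}

For the rest of this subsection the ground ring may be $k$ or $\Z$, and dg algebras are free as graded modules over it. For $d\neq 0$ let $\Theta_d$ be the free associative algebra on a closed generator $t$ of degree $-d$. A module over $S\otimes\Theta_d$ is an $S$-module $X$ with a closed endomorphism $f$ of degree $-d$, and we denote it by $(X,f)$. Let
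\[ \Nil_d(S)\subset \Perf(S\otimes\Theta_d)\]
be the thick subcategory generated by
\[ (S,0)\simeq\cone\big(t:(S\otimes\Theta_d)[d]\to S\otimes\Theta_d\big).\]
Let $\Lambda_d$ be the derived endomorphism algebra of the trivial $\Theta_d$-module. Its cohomology has rank one in degrees $0$ and $d+1$, and vanishes elsewhere (if $d=-1$ the two degrees coincide, and we never use this case). Since $\REnd(S,0)\simeq S\otimes\Lambda_d$, there is an equivalence
\begin{equation}\label{eq:koszul}
 \Perf(S\otimes\Lambda_d)\simeq\Nil_d(S),\qquad X\otimes\Lambda_d\mapsto (X,0)\quad\text{for }X\in\Perf(S).
\end{equation}

\begin{lemma}\label{lem:nil}
If $H^*(S)$ is bounded and $X\in\Perf(S)$, then $(X,f)\in\Nil_d(S)$ for every $f$.
\end{lemma}

\begin{proof}
The standard bimodule resolution of $\Theta_d$ gives a triangle
\[ (X\otimes\Theta_d)[d]\to X\otimes\Theta_d\to (X,f),\]
so $(X,f)$ is perfect. Let $\mathcal L$ be the localizing subcategory generated by the compact object $(S,0)$. Choose a triangle $Y\to (X,f)\to Y'$ with $Y\in\mathcal L$ and $\RHom((S,0),Y')=0$. The last condition says that $t$ is bijective on $H^*(Y')$.

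On the other hand, $t$ is locally nilpotent on the cohomology of every object of $\mathcal L$. It is nilpotent on $H^*(X)$, which is bounded. Hence it is locally nilpotent on $H^*(Y')$, and $Y'=0$. So $(X,f)$ is a compact object of $\mathcal L$, and by \cite{Ne} it lies in the thick subcategory generated by $(S,0)$.
\end{proof}

\subsection{Negative $K$-groups}
A sequence of dg categories $\CA'\to\CA\to\CA''$ is {\em exact} if $\Perf(\CA')\to\Perf(\CA)$ is fully faithful and its Verdier quotient is identified with $\Perf(\CA'')$ up to direct summands. Tensoring with a dg algebra over $k$ preserves exactness \cite{Dr}.

\begin{theorem}[\cite{Sch}]\label{thm:schlichting}
There are Morita invariant functors $K_j$, $j\leq 0$, on dg categories, such that $K_0(\CA)$ is the Grothendieck group of $\Perf(\CA)$ and every exact sequence induces a natural long exact sequence
\[ K_0(\CA')\to K_0(\CA)\to K_0(\CA'')\to K_{-1}(\CA')\to K_{-1}(\CA)\to\cdots.\]
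These functors are additive on semiorthogonal decompositions and on exact triangles of functors.
\end{theorem}

We need one part of Bass' fundamental theorem.

\begin{lemma}\label{lem:bass}
For a dg algebra $S$ over $k$ and $p\geq 0$ there is a surjection
\[ K_0\big(S\otimes k[z_1^{\pm1},\dots,z_p^{\pm1}]\big)\to K_{-p}(S),\]
natural in $S$.
\end{lemma}

\begin{proof}
Let $\mathcal N\subset\Perf(S[z])$ be the thick subcategory generated by $S=S[z]/(z)$. The quotient is $\Perf(S[z^{\pm1}])$ up to summands. Let $i:\Perf(S)\to\mathcal N$ make $z$ act by zero, and let $r:\mathcal N\to\Perf(S)$ forget $z$. Then $ri=\mathrm{id}$.

The triangle $X[z]\to X[z]\to iX$ shows that the image of $K_{j-1}(S)$ in $K_{j-1}(\mathcal N)$ maps to zero in $K_{j-1}(S[z])$. Therefore the composite
\[ K_j(S[z^{\pm1}])\to K_{j-1}(\mathcal N)\xrightarrow{\;r\;} K_{j-1}(S)\]
is surjective. Apply this $p$ times.
\end{proof}

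\subsection{Simply connected dg algebras}

\begin{definition}
A dg algebra $E$ over $k$ is {\em simply connected} if $H^0(E)=k$ and $H^i(E)=0$ for $i<0$ and for $i=1$. A morphism $\phi:E'\to E$ of simply connected dg algebras is {\em $n$-connected} if $\cone(\phi)$ is in degrees $\geq n$.
\end{definition}

No finiteness is assumed of $H^*(E)$. The unit $k\to E$ is always $2$-connected, and $\Lambda_d$ is simply connected for $d\geq 1$.

\begin{lemma}\label{lem:tensor}
Let $E$ be simply connected. Let $M$ be a right module in degrees $\geq n$ and $M'$ a left module in degrees $\geq n'$. Then $M\otimes_EM'$ is in degrees $\geq n+n'$.
\end{lemma}

\begin{proof}
Put $M_n=M$ and
\[ M_{j+1}=\cone\big(H^j(M_j)\otimes E[-j]\to M_j\big),\]
where the map induces the identity on $H^j$. Since $H^0(E)=k$ and $H^1(E)=0$, the module $M_j$ is in degrees $\geq j$ by induction. Hence the homotopy colimit of the $M_j$ is zero.

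The fibre of $M_j\otimes_EM'\to M_{j+1}\otimes_EM'$ is in degrees $\geq j+n'$. So this map is injective on $H^i$ for $i<n+n'$. Passing to the colimit proves the assertion.
\end{proof}

The next $t$-structure is a special case of those used in \cite{BL}. The argument is that of \cite[1.3]{BBD}.

\begin{lemma}\label{lem:tstructure}
Let $E$ be simply connected and let $R$ be a Laurent polynomial ring over $k$ in finitely many variables. Then $\Perf(R\otimes E)$ has a bounded $t$-structure whose heart consists of the objects $N\otimes E$, with $N$ a finitely generated $R$-module.
\end{lemma}

\begin{proof}
Every such $N$ is perfect over $R$, so
\[ \RHom_{R\otimes E}(N\otimes E,N'\otimes E)\simeq\RHom_R(N,N')\otimes E.\]
In particular
\begin{equation}\label{eq:lowext}
\Ext^i_{R\otimes E}(N\otimes E,N'\otimes E)=\Ext^i_R(N,N')\qquad\text{for } i\leq 1.
\end{equation}
Let $\CH_i$ be the class of objects $(N\otimes E)[-i]$. By \eqref{eq:lowext} we have $\CH_i*\CH_i\subset\CH_i$.

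We claim that $\CH_i*\CH_j\subset\CH_j*\CH_i$ for $i>j$. An object of the left side is determined by a class in $\Ext^{j-i+1}$. If $i>j+1$, the class is zero. If $i=j+1$, it comes from a homomorphism $u$ of $R$-modules, and the object lies in $(\ker u\otimes E)[-j]*(\operatorname{coker}u\otimes E)[-i]$.

Consequently every object of the triangulated subcategory generated by $\CH_0$ lies in some $\CH_p*\CH_{p+1}*\dots*\CH_q$. Together with the vanishing of negative Ext groups, this gives a bounded $t$-structure on that subcategory. A triangulated category with a bounded $t$-structure is idempotent complete \cite{LC}. Our subcategory contains $R\otimes E$, so it is all of $\Perf(R\otimes E)$.
\end{proof}

\section{Approximation of perfect modules}\label{sec:approx}
In this section and the next, $A$ is a smooth and proper dg algebra over $k$. We first attach some constants to it.

Choose $a\geq 0$ such that $H^i(A)=0$ for $|i|>a$. The perfect bimodule $A\oplus A[-3]$ has class zero in the Grothendieck group. By Thomason's classification of dense subcategories \cite{Th}, it lies in the triangulated subcategory generated by the free bimodule, with no need to take summands. So there are integers $\ell\geq 1$, $b\geq 0$ and $s_1,\dots,s_\ell\in[-b,b]$ with
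\begin{equation}\label{eq:diagonal}
 A\oplus A[-3]\in (A\otimes A)[s_1]*\dots*(A\otimes A)[s_\ell].
\end{equation}
Put
\[ e:=\ell(a+1),\qquad c:=a+2b+e.\]
These numbers depend only on $A$.

\begin{notation}
Let $R$ and $E$ be as in Lemma \ref{lem:tstructure}, and put
\[ \CD=\Perf(R\otimes E),\qquad \CC=\Perf(A\otimes R\otimes E).\]
Since $A$ is proper, restriction of scalars gives a functor $U:\CC\to\CD$. Its left adjoint is $X\mapsto A\otimes X$. For an interval $I\subset\Z$ we use the following subcategories.
\begin{itemize}
\item $\CD^I$ consists of the objects whose cohomology, for the $t$-structure of Lemma \ref{lem:tstructure}, lies in the degrees belonging to $I$.
\item $\CC^I$ consists of the objects $M$ with $UM\in\CD^I$.
\item $\CW^I\subset\CC$ is the closure of $\{A\otimes X\mid X\in\CD^I\}$ under extensions and direct summands.
\end{itemize}
\end{notation}

Tensoring \eqref{eq:diagonal} with $M\in\CC$ over $A$ gives
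\begin{equation}\label{eq:resolution}
 M\oplus M[-3]\in (A\otimes UM[s_1])*\dots*(A\otimes UM[s_\ell]).
\end{equation}
From the choice of $a$ and from \eqref{eq:resolution} we get
\begin{equation}\label{eq:windows}
 \CW^{[p,q]}\subset\CC^{[p-a,\,q+a]},\qquad \CC^{[p,q]}\subset\CW^{[p-b,\,q+b]}.
\end{equation}

The truncations of $UM$ need not be $A$-modules. We truncate the terms of \eqref{eq:resolution} instead, at staggered levels. This is in the spirit of the approximation of complexes by Lipman and Neeman \cite{LN}.

\begin{lemma}\label{lem:cut}
Let $Z\in(A\otimes X_1)*\dots*(A\otimes X_l)$ with all $X_i\in\CD^{\geq u}$, and let $r\geq u$. Then there is a morphism $N\to Z$ with
\[ N\in\CW^{[u,\,r+l(a+1)]},\qquad \cone(N\to Z)\in\CC^{>r}.\]
\end{lemma}

\begin{proof}
We use induction on $l$. For $l=0$ we have $Z=0$. For $l\geq 1$ write
\[ Z=\cone(A\otimes X_l[-1]\to Z_1),\qquad Z_1\in(A\otimes X_1)*\dots*(A\otimes X_{l-1}).\]
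Let $X'=\tau_{\leq r+a}X_l$ and $X''=\tau_{>r+a}X_l$, so that $A\otimes X''\in\CC^{>r}$. Apply the induction hypothesis to $Z_1$ and the integer $r+a+1$. We get $N_1\to Z_1$ with $N_1\in\CW^{[u,\,r+l(a+1)]}$, whose cone $Z_1''$ lies in $\CC^{>r+a+1}$.

Since $X'[-1]\in\CD^{\leq r+a+1}$, we have
\[ \Hom_\CC(A\otimes X'[-1],Z_1'')=\Hom_\CD(X'[-1],UZ_1'')=0.\]
Hence the composite $A\otimes X'[-1]\to A\otimes X_l[-1]\to Z_1$ lifts to $N_1$. Let $N$ be the cone of a lift. Then $N\in N_1*(A\otimes X')$, so $N$ lies in the required subcategory. The $3\times 3$ lemma gives a morphism $N\to Z$ whose cone lies in $Z_1''*(A\otimes X'')\subset\CC^{>r}$.
\end{proof}

\begin{lemma}\label{lem:generate}
The group $K_0(A\otimes R\otimes E)$ is generated by the classes of objects of $\CW^{[0,c]}$.
\end{lemma}

\begin{proof}
Let $G$ be the subgroup they generate. A shift changes a class only by a sign. So $G$ contains the class of every object of $\CW^{[u,v]}$ whenever $v-u\leq c$.

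Let $M\in\CC^{[p,q]}$. We prove $[M]\in G$ by induction on $q-p$. If $q-p<a+e$, this follows from the second inclusion in \eqref{eq:windows}.

Suppose that $q-p\geq a+e$. Apply Lemma \ref{lem:cut} to $Z=M\oplus M[-3]$, using \eqref{eq:resolution}, with $u=p-b$ and $r=p$. We obtain $N\to Z$ with $N\in\CW^{[p-b,\,p+e]}$, so $[N]\in G$. Let $M'$ be the cone of the composite $N\to Z\to M$. By the octahedral axiom,
\[ M'\in\cone(N\to Z)*M[-2]\subset\CC^{>p}.\]
Also $M'\in M*N[1]$, and $N\in\CC^{\leq p+e+a}\subset\CC^{\leq q}$. Therefore $M'\in\CC^{[p+1,q]}$. By induction $[M']\in G$, and hence $[M]=[N]+[M']\in G$.
\end{proof}

The constant $c$ does not depend on the number of variables of $R$. This lets us treat all negative $K$-groups at once, as in the vanishing theorems of \cite{Sch,AGH}.

\begin{theorem}\label{thm:stable}
Let $\phi:E'\to E$ be an $n$-connected morphism of simply connected dg algebras, with $n\geq a+c+2$. Then $K_j(A\otimes E')\to K_j(A\otimes E)$ is surjective for all $j\leq 0$.
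\end{theorem}

\begin{proof}
By Lemma \ref{lem:bass}, it suffices to prove that $K_0(A\otimes R\otimes E')\to K_0(A\otimes R\otimes E)$ is surjective for every Laurent polynomial ring $R$. Write $\CW'$ and $\CW$ for the categories $\CW^{[0,c]}$ attached to $E'$ and $E$, and $\phi^*$ for extension of scalars.

The category $\CW'$ is the closure under extensions and summands of the objects $(A\otimes N\otimes E')[-i]$, where $N$ is a finitely generated $R$-module and $0\leq i\leq c$. For two such objects $M_1$ and $M_2$, the cone of
\begin{equation}\label{eq:homcomparison}
 \RHom(M_1,M_2)\to\RHom(\phi^*M_1,\phi^*M_2)
\end{equation}
is
\[ \big(A\otimes\RHom_R(N_1,N_2)\otimes\cone(\phi)\big)[i_1-i_2].\]
It is in degrees $\geq n-a-c\geq 2$. This property of the cone is preserved by extensions and summands in each variable. Hence \eqref{eq:homcomparison} is bijective on $H^0$ and $H^1$ for all $M_1,M_2\in\CW'$.

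By the bijectivity on $H^1$, the essential image of $\CW'$ is closed under extensions. By the bijectivity on $H^0$ and the splitting of idempotents, it is closed under summands. It contains the objects $(A\otimes N\otimes E)[-i]$ for $0\leq i\leq c$, so it contains $\CW$. Lemma \ref{lem:generate} finishes the proof.
\end{proof}

\section{Comparison of $K$-groups}\label{sec:comparison}
We now remove the dependence on $A$ from the hypothesis of Theorem \ref{thm:stable}. The tool is the construction of Land and Tamme \cite{LT}, applied to the fibre product $E'\times_EE'$. We recall it in the form we need.

Let $\phi:E'\to E$ be a morphism of dg algebras. Let $\Gamma$ be the dg category with two objects $P_1$ and $P_2$ and with morphism complexes
\[ \Gamma(P_1,P_1)=\Gamma(P_2,P_2)=E',\qquad\Gamma(P_1,P_2)=E,\qquad\Gamma(P_2,P_1)=0.\]
Let $\iota_1,\iota_2:E'\to\Gamma$ be the two inclusions. Let $\pi:\Gamma\to E$ be the functor given by $\phi$ on endomorphisms and by the identity on $\Gamma(P_1,P_2)$.

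Let $u:P_1\to P_2$ correspond to $1\in E$, and put
\[ L=\cone(u)\in\Perf(\Gamma),\qquad P=\REnd(L).\]
The morphism $u$ commutes with the actions of $E'$ on $P_1$ and $P_2$. So $E'$ acts on $L$, which gives a morphism $\delta:E'\to P$.

Let $\CQ$ be the dg quotient of $\Perf(\Gamma)$ by the thick subcategory generated by $L$. In $\CQ$ the morphism $u$ is invertible, so $P_2$ generates $\CQ$. Let $Q$ be a cofibrant model of its endomorphism algebra. We have an exact sequence
\begin{equation}\label{eq:exact}
 \Perf(P)\to\Perf(\Gamma)\to\Perf(Q).
\end{equation}
Since $\pi$ annihilates $L$, it induces a morphism $\psi:Q\to E$.

\begin{lemma}\label{lem:improve}
Suppose that $E'$ and $E$ are simply connected and that $\phi$ is $n$-connected with $n\geq 2$. Then $P$ and $Q$ are simply connected, and both $\delta$ and $\psi$ are $(n+1)$-connected.
\end{lemma}

\begin{proof}
Put $V=\cone(\phi)$. As a complex, $P$ is the fibre of $(\phi,-\phi):E'\oplus E'\to E$, and $\delta$ is the diagonal. So $\cone(\delta)\simeq V[-1]$, which is in degrees $\geq n+1$.

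Next, we have $\RHom(P_1,L)\simeq V$ and $\RHom(L,P_2)\simeq V[-1]$. The coreflection of $P_2$ into the localizing subcategory generated by $L$ is $\RHom(L,P_2)\otimes_PL$. Therefore morphisms in the quotient are computed by the triangle
\[ \RHom(L,P_2)\otimes_P\RHom(P_1,L)\to\Gamma(P_1,P_2)\to\CQ(P_1,P_2);\]
see \cite{Dr,Ne}. The middle term is $E$, and $\pi$ provides a left inverse $\CQ(P_1,P_2)\to E$ of the second arrow. Composition with $u$ identifies this left inverse with $\psi$. It follows that the fibre of $\psi$ is $V\otimes_PV$.

The algebra $P$ is simply connected, because $\cone(\delta)$ is in degrees $\geq 3$. By Lemma \ref{lem:tensor}, $V\otimes_PV$ is in degrees $\geq 2n$. Thus $\cone(\psi)$ is in degrees $\geq 2n-1\geq n+1$. In particular $Q$ is simply connected.
\end{proof}

\begin{theorem}\label{thm:comparison}
Let $A$ be a smooth and proper dg algebra over $k$, and let $\phi:E'\to E$ be a $2$-connected morphism of simply connected dg algebras. Then
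\[ \phi_*:K_j(A\otimes E')\to K_j(A\otimes E)\]
is surjective for all $j\leq 0$.
\end{theorem}

\begin{proof}
Write $F_j(-)=K_j(A\otimes-)$. Let $(H_n)$ be the assertion that $F_j(\phi)$ is surjective for every $n$-connected $\phi$ and every $j\leq 0$. Theorem \ref{thm:stable} gives $(H_n)$ for large $n$. So it is enough to show that $(H_{n+1})$ implies $(H_n)$ when $n\geq 2$.

Let $\phi$ be $n$-connected and $j\leq 0$. Tensoring \eqref{eq:exact} with $A$ gives an exact sequence
\begin{equation}\label{eq:les}
 F_j(\Gamma)\to F_j(Q)\to F_{j-1}(P)\to F_{j-1}(\Gamma).
\end{equation}
By additivity, $\iota_1$ and $\iota_2$ identify $F_i(\Gamma)$ with $F_i(E')\oplus F_i(E')$ for all $i\leq 0$. Under this identification the composite
\[ F_{j-1}(E')\xrightarrow{\;\delta_*\;}F_{j-1}(P)\to F_{j-1}(\Gamma)\]
is $x\mapsto(-x,x)$, so it is injective. By Lemma \ref{lem:improve} and $(H_{n+1})$, the map $\delta_*$ is surjective. Hence the last map in \eqref{eq:les} is injective, and the first is surjective.

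By Lemma \ref{lem:improve} and $(H_{n+1})$ again, $\psi_*:F_j(Q)\to F_j(E)$ is surjective. So $\pi_*:F_j(\Gamma)\to F_j(E)$ is surjective. But $\pi_*(x,y)=\phi_*(x+y)$, and therefore $\phi_*$ is surjective.
\end{proof}

\begin{corollary}\label{cor:nil}
For $d\geq 1$, the group $K_0(\Nil_d(A))$ is generated by the classes of the objects $(X,0)$ with $X\in\Perf(A)$.
\end{corollary}

\begin{proof}
Apply Theorem \ref{thm:comparison} to $k\to\Lambda_d$ and use \eqref{eq:koszul}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Every object $(X,f)$ of $\Nil_d(A)$ is perfect over $A$, because the generator is. So $\tr(f)\in HH_d(A)$ is defined. An exact triangle in $\Nil_d(A)$ is represented by the cone of a closed morphism of cofibrant $A\otimes\Theta_d$-modules, and these modules are cofibrant over $A$. By Lemma \ref{lem:trace}, the rule $(X,f)\mapsto\tr(f)$ therefore defines a homomorphism
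\[ K_0(\Nil_d(A))\to HH_d(A).\]
It vanishes on the objects $(X,0)$, so it is zero by Corollary \ref{cor:nil}.

Now take any perfect $A$-module $X$, which we may assume cofibrant. Represent a given element of $\Ext^{-d}_A(X,X)$ by a closed endomorphism $f$. By Lemma \ref{lem:nil} the pair $(X,f)$ lies in $\Nil_d(A)$. Hence $\tr(f)=0$.
\end{proof}

\begin{remark}\label{rem:sharp}
Let $S$ be graded commutative with zero differential. Then the projection of its Hochschild complex onto the chains of length zero is a chain map. So every nonzero homogeneous element of $S$ has nonzero trace. The algebras $k[t]$ and $k[t]/(t^2)$ with $|t|=-2$ thus show that neither properness nor smoothness can be dropped from Theorem \ref{thm:C}.
\end{remark}

\section{Application: smooth categorical compactifications}\label{sec:application}
A compactification does not change the endomorphisms of a proper module. So Theorem \ref{thm:C} gives a necessary condition which can be tested on the category to be compactified.

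\begin{theorem}\label{thm:obstruction}
Let $B$ be a smooth dg algebra over $k$. Suppose that there is a homological epimorphism $\Phi:\Perf(A)\to\Perf(B)$ with $A$ smooth and proper. Then $\tr(f)=0$ in $HH_d(B)$ for every proper $B$-module $X$ and every $f\in\Ext_B^{-d}(X,X)$ with $d\geq 1$.
\end{theorem}

\begin{proof}
The module $X$ is perfect because $B$ is smooth, so the trace is defined. The underlying complex of $\Phi_*X$ is $\RHom_B(\Phi(A),X)$. Its cohomology is finite dimensional, since $\Phi(A)$ is perfect and $X$ is proper. As $A$ is smooth, $\Phi_*X$ is perfect, and Theorem \ref{thm:C} gives $\tr(\Phi_*f)=0$.

Since $\Phi_*$ is fully faithful, the counit is an isomorphism of pairs $(\Phi\Phi_*X,\Phi\Phi_*f)\cong(X,f)$. By Lemma \ref{lem:trace}, $\tr(f)$ is the image of $\tr(\Phi_*f)$, hence zero.
\end{proof}

\subsection{An example}
We construct an hfp category violating this condition. The ground ring is $\Z$ until further notice. Consider the following algebras with zero differential:
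\[ \Theta=\Z[t],\qquad C=\Z[\eps]/(\eps^2),\qquad \Lambda=\Z[y]/(y^2),\qquad |t|=|\eps|=-2,\quad |y|=3.\]
The trivial $\Theta$-module is resolved by the Koszul complex
\[ K=\Big(\Theta\oplus\Theta\cdot\theta,\;\; t\,\frac{\partial}{\partial\theta}\Big),\qquad |\theta|=-3.\]
Letting $y$ act by $\partial/\partial\theta$ makes $K$ a $\Lambda$-$\Theta$-bimodule and gives a quasi-isomorphism $\Lambda\simeq\Lambda_2$. The equivalence \eqref{eq:koszul} for $d=2$ is $M\mapsto M\otimes_\Lambda K$.

By Lemma \ref{lem:nil}, the pair $(C,\eps)$ lies in $\Nil_2(C)$. Hence there is $M\in\Perf(C\otimes\Lambda)$ with
\[ M\otimes_\Lambda K\simeq(C,\eps)\qquad\text{in }D(C\otimes\Theta).\]

The algebras $C$ and $\Lambda$ are not smooth, so we replace them by finite parts of their free resolutions. The cobar construction on the bar construction gives quasi-isomorphisms
\begin{align*}
 \Z\langle y_1,y_2,\dots\rangle&\to\Lambda, & |y_i|&=2i+1, & dy_i&=\sum_{0<j<i}\pm\, y_jy_{i-j},\\
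 \Z\langle \eps_1,\eps_2,\dots\rangle&\to C, & |\eps_i|&=1-3i, & d\eps_i&=\sum_{0<j<i}\pm\, \eps_j\eps_{i-j}.
\end{align*}
Let $\Lambda^{(m)}$ and $C^{(m)}$ be the dg subalgebras generated by the first $m$ variables. They are finite cell.

Over the tensor product of the two resolutions, $M$ is the image of a homotopy idempotent on a finite twisted complex. The twisted complex, the idempotent and the homotopy involve only finitely many variables. So for some $m$ there is a module $M_0\in\Perf(C^{(m)}\otimes\Lambda^{(m)})$ which gives $M$ after extension of scalars.

Fix such an $m$ and a cofibrant $M_0$. Put
\[ B_1=(\Lambda^{(m)})^{\op},\qquad B_2=C^{(m)}.\]
Then $M_0$ is a perfect $B_1$-$B_2$-bimodule, and $K$ is a right $B_1$-module with the closed endomorphism $t$. By construction,
\begin{equation}\label{eq:descent}
 \big(K\otimes_{B_1}M_0\otimes_{B_2}C,\;t\big)\simeq(C,\eps).
\end{equation}

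\begin{definition}
Let $\CB$ be the dg category with two objects whose algebra of morphisms is
\[ B=\begin{pmatrix} B_1& M_0\\ 0& B_2\end{pmatrix}.\]
\end{definition}

\begin{lemma}\label{lem:hfp}
$\CB$ is hfp over $\Z$.
\end{lemma}

\begin{proof}
The category $\CB$ is a retract of the category defined in the same way by the bimodule $M_0\oplus M_0[1]$. By \cite{Th}, this bimodule is quasi-isomorphic to a finitely generated semi-free bimodule $M_1$. The category defined by $M_1$ is finite cell: it is free on the generators of $B_1$, of $B_2$ and of $M_1$, taken in this order.
\end{proof}

Now fix a field $k$ and extend scalars from $\Z$ to $k$, keeping the same notation. Lemma \ref{lem:hfp} and \eqref{eq:descent} remain valid. In particular $B$ is smooth over $k$.

A $B$-module is a pair $(X_1,X_2)$ of modules over $B_1$ and $B_2$ with a structure map $X_1\otimes_{B_1}M_0\to X_2$. Let $X$ be the $B$-module with $X_1=K$ and $X_2=0$. Its cohomology is one dimensional, so $X$ is proper and hence perfect. Multiplication by $t$ defines a class
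\[ t_X\in\Ext_B^{-2}(X,X).\]

\begin{lemma}\label{lem:image}
Extension of scalars along $B\to B_2\to C$ takes the pair $(X,t_X)$ to $(C[1],\eps)$.
\end{lemma}

\begin{proof}
Let $e_1,e_2\in B$ be the diagonal idempotents. There is an exact triangle
\[ (K\otimes_{B_1}M_0)\otimes_{B_2}e_2B\to K\otimes_{B_1}e_1B\to X\]
of $B\otimes\Theta$-modules. The idempotent $e_1$ maps to zero in $C$, so the middle term vanishes after extension of scalars. The first term becomes the left side of \eqref{eq:descent}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
The category $\CB$ is hfp by Lemma \ref{lem:hfp}. By Lemmas \ref{lem:image} and \ref{lem:trace}, the map $HH_2(B)\to HH_2(C)$ sends $\tr(t_X)$ to $-\tr(\eps)$. This class is nonzero by Remark \ref{rem:sharp}. Thus the proper module $X$ has an endomorphism of degree $-2$ with nonzero trace. By Theorem \ref{thm:obstruction}, $B$ receives no homological epimorphism from a smooth and proper dg category.
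\end{proof}

For Theorem \ref{thm:B} we detect the same trace by means of a second proper module. Put $\Omega=\REnd_C(k)$. We use the following standard instance of Koszul duality.

\begin{lemma}\label{lem:koszul}
The functor $\RHom_C(-,k)$ is an anti-equivalence from $\Perf(C)$ to the category of proper left $\Omega$-modules.
\end{lemma}

\begin{proof}
The periodic resolution of $k$ shows that $H^*(\Omega)$ is free associative on one generator $s$ of degree $3$. So $\Omega\simeq\Theta_{-3}$. By Lemma \ref{lem:nil} with $S=k$, the proper modules form the thick subcategory generated by $k=\RHom_C(C,k)$.

It remains to see that the functor is a quasi-isomorphism on the endomorphisms of $C$. The algebra $\REnd_\Omega(k)$ has one dimensional cohomology in degrees $0$ and $-2$ and no other cohomology. So we only need $\eps$ to have nonzero image. The cone of $\eps:C[2]\to C$ consists of the first two terms of the periodic resolution. Its image therefore has cohomology $k[s]/(s^2)$, and is not a direct sum of shifts of $k$. Hence the image of $\eps$ is nonzero.
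\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Let $X'$ be the one dimensional $B$-module given by $B\to C\to k$. The module $X\oplus X'$ is proper and perfect, so $T=\REnd_B(X\oplus X')$ is a proper dg algebra.

Suppose that $\Perf(T)$ embeds fully faithfully into $\Perf(A)$, with $A$ smooth and proper. Denote the images of $X$, $X'$ and $t_X$ by $Y$, $Y'$ and $t_Y$. The algebra $\Omega$ acts on $Y'$ through
\[ \Omega\to\REnd_B(X')\simeq\REnd_A(Y').\]
Since $A$ is proper, $\RHom_A(-,Y')$ takes perfect $A$-modules to proper left $\Omega$-modules. Composing with the inverse of the anti-equivalence in Lemma \ref{lem:koszul}, we obtain a covariant functor
\[ \Psi:\Perf(A)\to\Perf(C).\]
We have quasi-isomorphisms of left $\Omega$-modules
\[ \RHom_A(Y,Y')\simeq\RHom_B(X,X')\simeq\RHom_C(X\otimes_BC,k),\]
compatible with the endomorphisms induced by $t_Y$ and $t_X$. By Lemma \ref{lem:image}, $\Psi$ takes $(Y,t_Y)$ to $(C[1],\eps)$. Thus $\tr(t_Y)$ maps to $-\tr(\eps)\neq 0$. This contradicts Theorem \ref{thm:C}.
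\end{proof}

\begin{remark}
Smoothness, properness and homological epimorphisms are preserved by derived base change. Passing to a residue field, we see that Theorem \ref{thm:A} also holds with $k$ replaced by any nonzero commutative ring. The integer $m$ and the bimodule $M_0$ come from a compactness argument, and we have not computed them.
\end{remark}

\end{document}
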